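# Closures of absolute period leaves in every stratum component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the closures of absolute period leaves, outside a proper algebraic subvariety, in every stratum component of genus at least three. The spin and hyperelliptic components are new. We then classify all leaf closures, with no exceptional set, in genus three, in every hyperelliptic component, and in every stratum with a simple zero and at most one zero of order at least five.

## 1. Introduction

Let $\mathcal H$ be a connected component of a stratum of holomorphic one-forms of genus $g\ge3$ with at least two zeros. The *leaf* of $x=(X,\omega)$ consists of the forms reached from $x$ by paths along which the class $\phi=[\omega]\in H^1(X;\mathbb C)$ is constant. Area is constant on leaves, and we normalise it to $1$. The group $G=\mathrm{SL}_2(\mathbb R)$ permutes the leaves. An *invariant subvariety* is a $\mathrm{GL}_2^+(\mathbb R)$-orbit closure.

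Two invariants constrain the closure of a leaf $L$:

* the smallest invariant subvariety $\mathcal M_L$ containing $L$;
* the closure $\Lambda_L\subset\mathbb C$ of its group of absolute periods. Up to $G$, this is a lattice, $\mathbb R+i\mathbb Z$, or $\mathbb C$.

Let $\mathcal M(\Lambda)$ be the set of area-one forms in $\mathcal M$ whose periods lie in $\Lambda$ and meet every component of $\Lambda$. If $\mathcal M$ has self-intersections, components and interiors are taken in its normalisation.

Winsor [W1, Questions 1.7 and 1.8] asked whether $\overline L$ is always a properly immersed real-analytic suborbifold. He also asked whether $\overline L=\overline{GL}$ whenever $L$ is not closed and $\Lambda_L=\mathbb C$.

**Previous results.** Complete classifications were known in genus two (McMullen [Mc]), in the principal strata (Calsamiglia–Deroin–Francaviglia [CDF]), and inside rank one invariant subvarieties (Ygouf [Yg]). Almost every leaf is dense ([W1], and Chaika–Weiss [CW] for all components).

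The strongest result on individual leaves is due to Winsor [W2]. He treats connected strata and the nonhyperelliptic component of $\mathcal H(g-1,g-1)$ with $g$ even. There he shows that, outside a proper algebraic subvariety, $\overline L$ is a component of $\mathcal H(\Lambda_L)$. He remarks that his approach can also address the other components, but defers this to a separate paper. I know of no available proof. Leaves inside the exceptional subvariety are not treated in [W2].

**New results.**

**Theorem A.** *Let $\mathcal H$ be any component as above. If $\mathcal M_L=\mathcal H$, then $\overline L$ is a connected component of $\mathcal H(\Lambda_L)$. The same conclusion holds for every leaf not contained in a certain finite union of proper invariant subvarieties.*

This is new for the spin and hyperelliptic components. The proof is independent of [W1, W2]. The second theorem removes the exceptional set.

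**Theorem B.** *Suppose that one of the following holds:*

1. *$g=3$;*
2. *$\mathcal H=\mathcal H^{hyp}(g-1,g-1)$;*
3. *forms in $\mathcal H$ have a simple zero and at most one zero of order $\ge5$.*

*Then every leaf $L$ is either closed or dense in a connected component of $\mathcal M_L(\Lambda_L)$. In particular, both of Winsor's questions have positive answers in $\mathcal H$.*

To my knowledge these are the first complete classifications in non-principal strata. In the remaining strata I do not classify all leaves lying in proper invariant subvarieties.

**Method.** Like Ygouf [Yg], we use that, because $G$ permutes the leaves, invariants of leaves are $G$-equivariant. In higher rank $G$ is no longer transitive on leaves, but this equivariance applies twice.

First, the stabiliser in $G$ of a closed leaf normalises the holonomy of that leaf. Zariski density turns a few Dehn twists into an arithmetic subgroup of $\mathrm{Sp}_4$ (§3). A Euclidean algorithm then shows that the closures of nearby leaves contain explicit submanifolds (§4). Second, $G$ carries a given leaf into this region in a Zariski dense set of ways, so these submanifolds point in all directions (§5).

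## 2. Preliminaries

We identify $H^1(X;\mathbb R)$ with $H_1(X;\mathbb R)$ by the intersection form. Write $\phi=a+ib$ and $P_\phi=\operatorname{span}_{\mathbb R}(a,b)$. Let $\rho$ be the map from relative to absolute cohomology. We use the following results.

**(R1)** There are countably many invariant subvarieties. Each is an immersed orbifold defined by real linear equations in period coordinates. This also holds in finite covers of strata [EM, EMM].

Each such $\mathcal M$ is algebraic, and $A_{\mathcal M}=\rho(T\mathcal M)\cap H^1(X;\mathbb R)$ is a symplectic sub-variation of Hodge structure [AEM, F1, F2]. The *rank* of $\mathcal M$ is $\frac12\dim A_{\mathcal M}$, and $\mathcal M$ is *arithmetic* if $A_{\mathcal M}$ is rational. The distinct Galois conjugates of $A_{\mathcal M}$ are mutually orthogonal real sub-variations [Wr, F1]. The monodromy group of $\mathcal H$ is Zariski dense in $\mathrm{Sp}_{2g}$ [F3].

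**(R2)** [EFW, Theorems 1.2, 1.3, 1.5] There is a finite union $\mathcal V$ of proper invariant subvarieties of $\mathcal H$ with two properties.

* It contains every proper invariant subvariety that is not arithmetic of rank one.
* For every square-tiled surface outside $\mathcal V$, the affine automorphisms act on $\ker\phi\subset H_1(X;\mathbb R)$ with Zariski dense image in $\mathrm{Sp}(\ker\phi)$.

**(R3)** [Ra, Ve, Oh] Finite index subgroups of the integer points of the unipotent radicals of two opposite rational parabolic subgroups of $\mathrm{Sp}_4$ generate an arithmetic subgroup.

**(R4)** [KZ] A stratum has at most one nonhyperelliptic component of each spin parity, and at most one in total if some zero has odd order. Hyperelliptic components have at most two zeros. The two components of $\mathcal H(2,2)$ have different parities.

Splitting a zero and bubbling a handle are local surgeries that preserve the existing absolute periods. Splitting into zeros of even order preserves parity. Bubbling raises the order of one zero by $2$, and changes the parity by an amount depending only on the surgery parameters.

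A set is *saturated* if it is a union of leaves. A *box* $B$ is a period chart that is the product of a ball in $\ker\rho$ and a convex open set of absolute periods. Its *plaques* are the subsets on which $\phi$ is constant. For a saturated set $K$, let $K_B$ be the set of absolute periods of the plaques of $B$ in $K$.

**Lemma 2.1.** *The subvariety $\mathcal M_L$ exists and is saturated. Almost every point of $L$ has orbit closure $\mathcal M_L$.*

*Proof.* By countability, some $\mathcal M$ is the orbit closure of every point in a positive measure subset of $L$. One of its linear branches then contains $\ker\rho$. So $T\mathcal M\supset\ker\rho$ everywhere, $\mathcal M$ is saturated, and $L\subset\mathcal M$. Every invariant subvariety containing $L$ contains $\mathcal M$. Hence only one such $\mathcal M$ exists. ∎

Let $\mathcal M$ be saturated and arithmetic of rank $r\ge2$, and let $\Lambda$ be $\mathbb C$ or $\mathbb R+i\mathbb Z$. Locally, $\mathcal M(\Lambda)$ is defined by $\langle a,b\rangle=1$, with $b$ held fixed in the second case. Call a leaf in $\mathcal M(\Lambda)$ *good* if $\mathcal M_L=\mathcal M$ and $\Lambda_L=\Lambda$.

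**Lemma 2.2.** *In a box, the periods of the leaves of $\mathcal M(\Lambda)$ that are not good form a countable union of closed analytic sets of codimension at least $2$. If every good leaf has closure with nonempty interior in $\mathcal M(\Lambda)$, then each such closure is a connected component of $\mathcal M(\Lambda)$.*

*Proof.* A proper saturated invariant subvariety of $\mathcal M$ has rank at most $r-1$, so its linear branches have codimension at least $2$ in $\mathcal M(\Lambda)$. If $\Lambda=\mathbb C$, then $\Lambda_L\ne\Lambda$ exactly when $P_\phi$ contains a nonzero rational vector. If $\Lambda=\mathbb R+i\mathbb Z$, then $\Lambda_L\neq\Lambda$ exactly when $P_\phi$ is rational. Both conditions have codimension $2r-2$.

Hence the union of the good leaves is dense and connected in each component of $\mathcal M(\Lambda)$. Let $L$ be good. The interior of $\overline L$ is saturated and meets $L$, so it contains $L$. If a good leaf $L'$ meets this interior, then $\overline{L'}\subset\overline L$. So $L$ meets the interior of $\overline{L'}$, and $\overline L=\overline{L'}$. Thus the leaf closure is locally constant on the union of the good leaves, which proves the lemma. ∎

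## 3. A leaf with arithmetic holonomy

The *holonomy group* $\Gamma(L)\subset \mathrm{Sp}(H_1(X;\mathbb Z))$ is the monodromy of loops in $L$. It fixes $\phi$. For a symplectic subspace $W$, let $\mathrm{Sp}(W)$ act trivially on $W^\perp$.

**Proposition 3.1.** *Every $\mathcal H$ contains a leaf $L$ such that $\Gamma(L)$ contains an arithmetic subgroup of $\mathrm{Sp}(W)$, for some rational symplectic subspace $W\subset\ker\phi$ of dimension $4$.*

### Step 1. Twists near a collision

Let $Y\in\mathcal H(2g-2)$ be horizontally periodic, with $g$ cylinders $C_i$, core classes $c_i$ and rational circumferences $w_i$. The complement of the cores is connected, so it is a sphere with $2g$ holes. Thus the $c_i$ span a rational Lagrangian $E$. We identify $\operatorname{Sym}^2E$ with an abelian group of symplectic maps, sending $c^2$ to $v\mapsto v+\langle c,v\rangle c$.

The horizontal separatrices cut a neighbourhood of the zero into $4g-2$ half-discs. Label a half-disc $i^+$ if it lies along the bottom of $C_i$, and $i^-$ if it lies along the top.

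Split the zero into zeros $z',z''$ of orders $m$ and $2g-2-m$. The small splittings form a punctured disc in a single leaf $L$, and their homology is identified with that of $Y$. A horizontal splitting corresponds to an arc of $2m+2$ consecutive half-discs. These become the half-discs at $z'$, and the two end ones are shared with $z''$.

Now raise $z'$ slightly. The bottom of $C_i$ is at $z'$ exactly when some $i^+$ is in the arc. Its top is at $z'$ exactly when every $i^-$ is interior to the arc. Put
$$s_i=\mathbf 1[\text{some } i^+\text{ is in the arc}]-\mathbf 1[\text{every } i^-\text{ is interior to the arc}].$$

On the holed sphere $\operatorname{Im}\omega$ is exact, and its primitive has two critical points at different heights. So the new surface is horizontally periodic with exactly one further cylinder $C_0$, which runs from $z''$ up to $z'$. Taking the boundary of a neighbourhood of the critical graph through $z'$ gives
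$$c_0=\sum s_ic_i,\qquad w_0=\sum s_iw_i>0.$$

Moving $z'$ horizontally by $t$ shears $C_0$ by $t$ and $C_i$ by $-s_it$. If $t$ is a common multiple of all the circumferences, this is a loop in $L$. Its monodromy is $\pm tT_s$, where
$$T_s=\frac{c_0^2}{w_0}-\sum_{i=1}^g s_i\frac{c_i^2}{w_i}\in\operatorname{Sym}^2(E\cap\ker\phi).$$

Let $\mathfrak u\subset\operatorname{Sym}^2E$ be the rational subspace of tensors having a nonzero multiple in $\Gamma(L)$. It contains every $T_s$. In Steps 2 and 3 we find a rational plane $F\subset E\cap\ker\phi$ with $\operatorname{Sym}^2F\subset\mathfrak u$.

### Step 2. The components $\mathcal H^{odd}(2,2)$ and $\mathcal H(3,1)$

Take the following cylinders. Saddle connections are listed from left to right, with $|\sigma_5|=|\sigma_1|$ and $|\sigma_4|=|\sigma_1|+|\sigma_2|$.

| | bottom | top |
|---|---|---|
| $C_1$ | $\sigma_1\sigma_2\sigma_3$ | $\sigma_3\sigma_4$ |
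| $C_2$ | $\sigma_4$ | $\sigma_2\sigma_5$ |
| $C_3$ | $\sigma_5$ | $\sigma_1$ |

Starting at the left end of $\sigma_2$ and turning counterclockwise, the half-discs in positions $1,\dots,10$ are
$$1^+,\ 3^-,\ 1^+,\ 1^-,\ 2^+,\ 1^-,\ 1^+,\ 2^-,\ 3^+,\ 2^-.$$
So $Y\in\mathcal H(4)$. A hyperelliptic involution would send $c_1$ to $-c_1$ and so exchange the two sides of $C_1$, which is impossible. Hence $Y\in\mathcal H^{odd}(4)$. We read off the following vectors $s$.

| component | arcs | vectors $s$ |
|---|---|---|
| $\mathcal H^{odd}(2,2)$ | 1–6; 4–9; 6–1 | $(1,1,-1)$; $(1,1,1)$; $(1,-1,1)$ |
| $\mathcal H(3,1)$ | 1–4; 2–5; 1–8 | $(1,0,-1)$; $(1,1,0)$; $(0,1,-1)$ |

In the second row, $z'$ is the simple zero for the first two arcs and the triple zero for the last.

The coefficients of $c_1c_2,c_1c_3,c_2c_3$ in $T_s$ are proportional to $(s_1s_2,s_1s_3,s_2s_3)$. In each row these three vectors are independent. So the $T_s$ span the three-dimensional space $\operatorname{Sym}^2F$, where $F=E\cap\ker\phi$.

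### Step 3. The components $\mathcal H^{hyp}(g-1,g-1)$

For $i<g$, let $C_i$ have top $\sigma_i$ and bottom $\tau_i$. Let $C_g$ have bottom $\sigma_0\sigma_1\cdots\sigma_{g-1}$ and top $\tau_{g-1}\cdots\tau_1\sigma_0$. There is one zero. Rotating each cylinder by $\pi$ gives an involution with $2g+2$ fixed points, so $Y\in\mathcal H^{hyp}(2g-2)$.

Split the zero at a half-disc along the bottom of $C_g$ and at its image under the involution. This inserts a saddle connection $\sigma_0'$ at any chosen place on the bottom of $C_g$, and at the mirror place on the top. The result lies in $\mathcal H^{hyp}(g-1,g-1)$.

Now lengthen $\sigma'_0$ and shorten $\sigma_0$, keeping their sum fixed. The change in $\phi$ is real and vanishes on the Lagrangian $E$, so it can be cancelled by shearing the cylinders. This gives a path in $L$. It ends at a small splitting of a surface of the same kind as $Y$, with $\sigma_0'$ in the role of $\sigma_0$, and we can split that surface at another place. So $L$ contains surfaces with $\sigma_0,\sigma_0'$ in any two gaps, possibly equal, of the cyclic word $\sigma_1\cdots\sigma_{g-1}$. The classes $c_i$ are unchanged along these paths.

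On such a surface $\sigma_0$ and $\sigma_0'$ join the two zeros, while for $i\geq1$ the loops $\sigma_i$ and $\tau_i$ are based at different zeros. Thus for any cyclic interval $I\subset\{1,\dots,g-1\}$ we can arrange that $\sigma_i$ is based at $z'$ exactly when $i\in I$. Raising $z'$ gives $s_i=-1$ for $i\in I$ and $s_i=1$ otherwise.

Use the four subsets $I\subset\{1,2\}$. Put
$$c=\sum_{i\ge3}c_i,\quad w=\sum_{i\ge3}w_i,\quad y=\frac cw,\quad y_i=\frac{c_i}{w_i},\quad D=c^2-w\sum_{i\ge3}\frac{c_i^2}{w_i}.$$
Expanding gives
$$w_0T_s=D+\sum_{i=1,2}s_i\Big(\frac{w_i}{w}D-w_iw\,(y_i-y)^2\Big)-s_1s_2\,w_1w_2\,(y_1-y_2)^2 .$$
This lies in $\mathfrak u$ for all four choices of signs, so the coefficients of $1,s_1,s_2,s_1s_2$ do too. Hence $(y_1-y)^2$, $(y_2-y)^2$ and $(y_1-y_2)^2$ lie in $\mathfrak u$. Take $F=\operatorname{span}(y_1-y,y_2-y)$.

### Step 4. The stabiliser of the leaf

In Steps 2 and 3, fix rational heights and vary the lengths, the twists and the size of a horizontal splitting. The real parts of the period coordinates fill an open set. So we can choose rational parameters for which the split surface $x$ is a square-tiled surface outside $\mathcal V$.

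By (R2), and since $\dim\ker\phi\ge4$, there is an affine automorphism $f$ of $x$ such that the intersection pairing between $F$ and $f_*F$ is nondegenerate. The derivative of $f$ fixes $x$ and permutes leaves, so it preserves $L$. Therefore $f_*$ normalises $\Gamma(L)$.

Thus $\Gamma(L)$ contains lattices in both $\operatorname{Sym}^2F$ and $\operatorname{Sym}^2f_*F$. These are opposite unipotent radicals in $\mathrm{Sp}(W)$, where $W=F\oplus f_*F$. By (R3), the proposition holds for these components.

### Step 5. The other components

The conclusion survives splitting a zero and bubbling a handle. Either surgery depends on finitely many choices of separatrix, so we pass to the finite index subgroup of loops that preserve the choices. Its monodromy still contains an arithmetic subgroup of $\mathrm{Sp}(W)$, which is finitely generated. Perform one sufficiently small surgery along finitely many loops realising the generators. This gives loops in one leaf, with the same monodromy on the old homology and trivial monodromy on any new handle.

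Repeated bubbling from $\mathcal H(3,1)$ reaches every stratum of genus $\ge4$ with exactly two zeros, both of odd order. From the two components of $\mathcal H(2,2)$ it reaches both parities when the two orders are even. If the last handle is very small, no involution exchanges the zeros, so the result is in a nonhyperelliptic component. By (R4), all components with two zeros are now covered. Splitting zeros gives all the others, again by (R4). ∎

## 4. A Euclidean algorithm in a bounded region

Holonomy is only locally defined, so we need an orbit closure statement for orbits confined to a ball.

A *frame* is a rational symplectic basis $(e_1,f_1,e_2,f_2)$ of a four-dimensional space $W$. For $\psi\in\operatorname{Hom}(W,\mathbb C)$, let $(p,q,z,z')$ be its values on the frame. Its area is $p\wedge q+z\wedge z'$, where $u\wedge v=\operatorname{Im}(\bar uv)$. Let $\Pi$ be the closure of $\mathbb Zp+\mathbb Zz+\mathbb Zz'$.

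* $\psi$ has **type I** if $\Pi=\mathbb C$. Then $\Sigma(\psi)$ is the set of $\psi'$ with the same $p$ and the same area.
* $\psi$ has **type II** if the identity component of $\Pi$ is a line $\ell$ and $p\notin\ell$. Then in defining $\Sigma(\psi)$ we also require $\psi'-\psi$ to take values in $\ell$.

**Proposition 4.1.** *Let $\Gamma\subset\mathrm{Sp}(W)$ be arithmetic. There are a finite set $S\subset\Gamma$, an open ball $R$ about $0$, and a nonempty open set $O\subset R$ with the following property. Let $\psi\in O$ have type I or II, and let $\mathcal O'$ be the set of points reached from $\psi$ by steps in $S$ without leaving $R$. Then, for some point $\gamma\psi$ reached in this way, $\overline{\mathcal O'}$ contains a neighbourhood of $\gamma\psi$ in $\gamma\Sigma(\psi)$.*

*Proof.* Let $O$ be a small neighbourhood of $(1,i,0,0)$. After applying an element of $\mathrm{GL}_2^+(\mathbb R)$ near the identity, we may assume that $p=1$ and that the area is $1$. Write $(z,z')=\alpha+i\beta$ with $\alpha,\beta\in\mathbb R^2$. The set
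$$\Omega=\{p=1,\ \text{area}=1,\ |\beta|_\infty<1\}$$
has coordinates $(\alpha,\beta,\operatorname{Re}q)$.

Let $J$ be the stabiliser of $e_1$ in $\mathrm{Sp}_4(\mathbb Z)$. It contains the *elementary moves* $z\mapsto z\pm z'$ and $z'\mapsto z'\pm z$. It also contains the normal Heisenberg subgroup $N$ generated by
$$(q,z,z')\mapsto(q+1,z,z'),\quad(q-z',z+1,z'),\quad(q+z,z,z'+1).$$
The group $N$ preserves $\beta$ and acts properly on $\Omega$. A bounded fundamental domain is $\Omega_0=\{\alpha\in[0,1)^2,\ \operatorname{Re}q\in[0,1)\}$.

Let $\mathcal O$ be the set reached from $\psi$ by $N$ and elementary moves without leaving $\Omega$. Its closure in $\Omega$ is stable under the same moves.

Call the sets $j\Sigma(\psi)$, for $j\in J$, *sheets*. In type I there is one sheet. In type II, let $\lambda:\mathbb C\to\mathbb R$ be the linear form with kernel $\ell$ and $\lambda(1)=1$. For some $m$, the values $\lambda(z),\lambda(z')$ stay in $\frac1m\mathbb Z$ along $J\psi$, and $\lambda(q)$ stays in one coset of that group. So the sheets are disjoint and locally finite, and each is parametrised by $\beta$.

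**Claim.** *$\overline{\mathcal O}$ contains a nonempty open subset of a sheet.*

In both types the entries of $\beta$ are rationally independent, since otherwise $\operatorname{Im}\Pi$ would be discrete. The subtractive Euclidean algorithm therefore gives points $\psi_n\in\mathcal O\cap\Omega_0$ and elementary matrices $E_n$ with
$$\beta_n\to0,\qquad\beta_{n+1}=E_n\beta_n,\qquad\alpha_{n+1}\equiv E_n\alpha_n \pmod{\mathbb Z^2}.$$
We use two observations.

(a) Suppose that $\beta\to0$ and $z'\to\zeta\in\mathbb R$ along a sequence in $\mathcal O$. Then for each $y\in(-1,1)$, the set $\overline{\mathcal O}$ contains a point with $z'=\zeta$ and $\operatorname{Im}z=y$. Indeed, $\operatorname{Im}z'$ is small and nonzero. Iterate $z\mapsto z\pm z'$ until $\operatorname{Im}z$ is within $|\operatorname{Im}z'|$ of $y$. Then reduce $z$ and $q$ by $N$, and pass to a limit.

(b) Every $\beta\in(-1,1)^2$ with rationally dependent entries can be brought to the form $(y,0)$ by elementary moves inside this square.

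*Type II.* By (a) and (b), the set $\overline{\mathcal O}\cap\overline{\Omega_0}$ contains points above a dense set of $\beta$, and hence above every $\beta\in(-1,1)^2$. Baire's theorem gives the claim.

*Type I.* Let $\mathcal A\subset\mathbb R^2/\mathbb Z^2$ be the set of limits of $\alpha$ along sequences in $\mathcal O$ with $\beta\to0$. It is closed and $\mathrm{SL}_2(\mathbb Z)$-invariant. Such a set is either the whole torus or a finite set of torsion points. Indeed, elementary moves produce a coordinate circle from a nontorsion point, or from torsion points of unbounded order, and the images of that circle are dense.

Suppose $\mathcal A$ is finite. Then $\alpha_n=r_n+\delta_n$ with $r_n\in\frac1m\mathbb Z^2$ and $\delta_n\to0$, so $\delta_{n+1}=E_n\delta_n$ for large $n$. Hence $\det(\delta_n,\beta_n)$ is eventually constant. It tends to $0$, so $\delta_n=t\beta_n$ for some $n$ and some $t\in\mathbb R$. But then $\operatorname{Re}-t\operatorname{Im}$ maps
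$$\mathbb Z+\mathbb Zz_n+\mathbb Zz_n'=\mathbb Z+\mathbb Zz+\mathbb Zz'$$
into $\frac1m\mathbb Z$. This contradicts type I.

So $\mathcal A$ is the torus, and (a) applies to every $\zeta$. When $z'=\zeta$, our moves translate $(\operatorname{Re}z,\operatorname{Re}q)$ by $(\zeta,0)$, $(1,-\zeta)$ and $(0,1)$. For transcendental $\zeta$, these vectors generate a dense subgroup of $\mathbb R^2$ by Kronecker's theorem. So $\overline{\mathcal O}$ contains every point of $\Omega$ with $z'$ real. By (b) it contains a dense subset of $\Omega$, hence all of $\Omega$. This proves the claim.

It remains to use only bounded steps in $\Gamma$. Since $N$ is normal, we may reduce by $N$ after each elementary move. So every point of $\mathcal O\cap\Omega_0$ is the end of a chain $j_k\psi$ in $\{\psi\}\cup\Omega_0$, with $j_0=1$. The steps $j_{k+1}j_k^{-1}$ lie in a finite set $S_0\subset J$ independent of $\psi$.

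Let $J'\subset\Gamma$ be a normal subgroup of finite index in $J$, with coset representatives $\mathcal T\ni1$. Choose $t_k\in\mathcal T$ with $t_kj_k\in J'$. The chain $t_kj_k\psi$ starts at $\psi$, stays in a fixed ball $R$, and has steps in $S=J'\cap\mathcal TS_0\mathcal T^{-1}$.

Thus $\overline{\mathcal O}\subset N\mathcal T^{-1}\overline{\mathcal O'}$. By the claim and Baire's theorem, $\overline{\mathcal O'}$ contains an open subset of a sheet. The sheets are locally finite and their union contains $\mathcal O'$, so $\mathcal O'$ meets this open subset. ∎

Extend $\Sigma$ to classes $\phi\in H^1(X;\mathbb C)$ by keeping $\phi|_{W^\perp}$ fixed.

**Corollary 4.2.** *There are a box $B_0\subset\mathcal H$, a frame in its homology, and a nonempty open set $U$ of area-one forms in $B_0$ with the following property. If $x\in U$ has leaf $L$, and $\phi|_W$ has type I or II, then $(\overline L)_{B_0}$ contains a neighbourhood of $\phi$ in $\Sigma(\phi)$.*

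*Proof.* Centre $B_0$ at a point of the leaf from Proposition 3.1. Its class $\phi_0$ vanishes on $W$. Follow finitely many loops realising $S$. For all $\phi$ near $\phi_0$ and all $\gamma\in S$, the plaques with periods $\phi$ and $\gamma\phi$ then lie in one leaf.

Proposition 4.1 remains true for $\varepsilon R$ and $\varepsilon O$. For small $\varepsilon$, let $U$ consist of the area-one forms with $\phi|_W\in\varepsilon O$ and $\phi|_{W^\perp}$ near $\phi_0|_{W^\perp}$. Then $(\overline L)_{B_0}$ contains a neighbourhood of $\gamma\phi$ in $\gamma\Sigma(\phi)$. The finite chain from $\phi$ to $\gamma\phi$ is also valid for nearby points, so we can pull this neighbourhood back to $\phi$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *Suppose $x$ has orbit closure $\mathcal H$. For each $h\in G$ with $hx\in U$, transport the frame of Corollary 4.2 back to $x$. The resulting frames are Zariski dense in the variety of symplectic quadruples in $H_1(X;\mathbb C)$.*

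*Proof.* Shrink $U$ to a ball and fix a path from $U$ to $x$. Following this path and returning to $U$ along the $G$-orbit gives a subset $\mathcal G$ of the monodromy group $\Gamma_{\mathcal H}$.

For $k\ge3$, consider the connected finite cover of $\mathcal H$ given by monodromy modulo $k$. The closures of the finitely many lifted orbits cover it, and the deck group permutes them transitively. So each has interior, and by (R1) each is the whole cover. Hence $\mathcal G$ and $\Gamma_{\mathcal H}$ have the same image modulo $k$.

An integer polynomial vanishing on $\mathcal G$ therefore vanishes on $\Gamma_{\mathcal H}$ modulo every $k$, and so vanishes on $\Gamma_{\mathcal H}$. Thus $\mathcal G$ is Zariski dense in $\mathrm{Sp}_{2g}$, which acts transitively on symplectic quadruples. ∎

Below, *generic* means outside a proper Zariski closed set.

**Lemma 5.2.** *Let $\phi$ have area one, and put $P=P_\phi$.*

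1. *If $P$ is not rational, then $\phi|_W$ has type I or II for a generic frame.*
2. *If $P$ contains no nonzero rational vector and is not defined over a quadratic field, then $\phi|_W$ has type I for a generic frame.*
3. *Let $0\neq v\in H_1(X;\mathbb R)$. Over any Zariski dense set of frames, the spaces $V(v)=\{u\in W_{\mathbb R}:u\perp e_1,\ u\perp v\}$ span $v^\perp$.*

*Proof.* Put $Q=\operatorname{span}(e_1,e_2,f_2)$. Suppose $P$ restricts injectively to $Q$. Then type I means that $P|_Q$ contains no nonzero rational vector. Type II means that its rational vectors span a line that does not vanish on $e_1$. A rational vector in $P|_Q$ lies in $P^\sigma|_Q$ for every $\sigma\in\operatorname{Aut}(\mathbb C)$, where we complexify $P$ to form its conjugates.

(1) Choose $\sigma$ with $P^\sigma\ne P$. For generic $e_1$, the spaces $P\cap e_1^\perp$ and $P^\sigma\cap e_1^\perp$ are lines. They are independent modulo $e_1$, because $2g>4$. For generic $e_2,f_2$, they therefore have independent restrictions to $Q$. Under this Zariski open condition, $P|_Q$ is a plane, and none of its nonzero rational vectors vanishes on $e_1$. This gives (1).

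(2) The plane $P$ has at least three conjugates, and the intersection of all its conjugates is zero. So there are three distinct conjugates $P_1,P_2,P_3$ with zero intersection. Choose generic $v_i\in P_i^\perp$, and let $Q$ be their three-dimensional span.

The restrictions of $v_2$ and $v_3$ to $P_1$ range over the annihilators of $P_1\cap P_2$ and $P_1\cap P_3$. These are nonzero and together span $P_1^*$. So $P_1$ restricts injectively to $Q$, and likewise $P_2$ and $P_3$. A vector common to the three restrictions kills every $v_i$, so it is zero. These conditions on $Q$ are Zariski open, and for rational $Q$ they imply type I. A generic three-dimensional space comes from a frame, so (2) follows.

(3) Suppose $y\notin\mathbb Rv$ is orthogonal to all these spaces. Write $y_W,v_W$ for the symplectic projections to $W$. Then $y_W\wedge v_W\wedge e_1=0$ on a Zariski dense set of frames, and hence for all frames. But we can choose $W$ with $y_W,v_W$ independent, and then choose $e_1\in W$ outside their span. ∎

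*Proof of Theorem A.* Suppose $\mathcal M_L=\mathcal H$. Then $\Lambda_L$ is not a lattice, since otherwise $L$ would lie in a locus of torus covers. So we may assume that $\Lambda=\Lambda_L$ is $\mathbb C$ or $\mathbb R+i\mathbb Z$. Put $K=\overline L$, and let $B$ be a box meeting $L$. Let $\mathcal P$ be the manifold of absolute periods of $\mathcal H(\Lambda)\cap B$. By Lemma 2.2, it suffices to show that $K_B$ has interior in $\mathcal P$.

Let $\phi\in K_B$ be the period of a good leaf. By Lemma 2.1, its plaque contains a point with dense orbit. The group $G$ permutes leaf closures, preserves types, and commutes with the construction of $\Sigma$. So Corollary 4.2 and Lemmas 5.1 and 5.2(1) give the following.

> $(\ast)$ For a Zariski dense set of frames, $K_B$ contains a neighbourhood of $\phi$ in $\Sigma(\phi)$.

For $\zeta\in\mathbb C^*$, let $v_\zeta=\zeta\wedge\phi\in P_\phi$. Adding $\zeta u$ to $\phi$, with $u$ real, changes the area by $\pm\langle u,v_\zeta\rangle$. So $\Sigma(\phi)$ contains $\phi+\zeta V(v_\zeta)$. This holds for every $\zeta$ in type I, and for $\zeta\in\ell$ in type II.

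Call a good $\phi$ *very good* unless $\Lambda=\mathbb C$ and $P_\phi$ is defined over a quadratic field. The points that are not very good still form a countable union of closed analytic sets.

The set $K_B$ contains a very good point. Indeed, by $(\ast)$ and Lemma 5.2(3), it contains a segment $\phi+t\zeta u$ through a period $\phi$ of $L$, with $u\notin P_\phi$. The plane $P$ varies along this segment, so all but countably many of its points are very good.

At a very good $\phi\in K_B$, the tangent spaces of the manifolds in $(\ast)$ span $T_\phi\mathcal P$:

* If $\Lambda=\mathbb R+i\mathbb Z$, the type is II and $\ell=\mathbb R$. By Lemma 5.2(3) we obtain $b^\perp=T_\phi\mathcal P$.
* If $\Lambda=\mathbb C$, the generic type is I by Lemma 5.2(2). We obtain $\zeta v_\zeta^\perp$ for every $\zeta$. The choices $\zeta=1,\ i,\ 1+i$ span a space of dimension $4g-1$, which is $T_\phi\mathcal P$.

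Now let $Z\subset K_B$ be a connected analytic submanifold that contains a very good point and has the largest possible dimension. Very good points are residual in $Z$. Suppose $\dim Z<\dim\mathcal P$.

There are countably many frames, and for each frame the relevant manifolds $\Sigma$ are leaves of an analytic foliation of an open subset of $\mathcal P$. Choose countably many local analytic vector fields spanning these foliations. At each very good point of $Z$, one of these fields is not tangent to $Z$ and has a short trajectory in $K_B$.

By Baire's theorem, one field and one time interval work on a dense subset of some open subset of $Z$. Since $K_B$ is closed, it contains the flow-out of that open subset. Near a point where the field is not tangent to $Z$, the flow-out is an analytic submanifold of dimension $\dim Z+1$ containing very good points. This contradicts maximality. So $Z$ is open in $\mathcal P$, which proves the first assertion.

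Finally, let $L\not\subset\mathcal V$ with $\mathcal M_L\ne\mathcal H$. By (R2), $\mathcal M_L$ is arithmetic of rank one, so $\Lambda_L$ is a lattice. Then $\phi$ is locally constant on the closed set $\mathcal H(\Lambda_L)$, and $L$ is one of its components. ∎

## 6. Proof of Theorem B

We use three further results.

**(R5)** [Yg] In a rank one invariant subvariety, the leaves are either all closed or all dense in the area-one locus.

**(R6)** [Ap, Theorem 1.1] In a hyperelliptic component of genus $\ge3$, every $\mathrm{GL}_2^+(\mathbb R)$-orbit is closed, dense, or contained in a locus of branched covers.

**(R7)** [Ka, Mc, CDF], using Ratner's theorem. Let $\phi\in\operatorname{Hom}(\mathbb Z^4,\mathbb C)$ have area one and nondiscrete period closure $\Lambda$. Suppose it is not an eigenform for real multiplication. Then $\mathrm{Sp}_4(\mathbb Z)\phi$ is dense among the area-one classes whose periods lie in $\Lambda$ and meet all its components.

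**Lemma 6.1.** *Suppose that, on an open subset of $L$, the class $\phi$ lies in a constant rational sub-Hodge structure of $H^1(X)$. Then $L$ is closed.*

*Proof.* By analytic continuation, the substructure stays constant along every path in $L$. So the Hodge norms of an integral basis are constant. In a relatively compact box there are only finitely many possibilities for this basis, and hence for $\phi$. ∎

**Proposition 6.2.** *Let $\mathcal M$ be saturated and arithmetic of rank two. Then either all its leaves are closed, or every good leaf is dense in a component of $\mathcal M(\Lambda)$.*

*Proof.* We adapt McMullen's genus two argument [Mc]. Pass to a finite cover with level structure. The rational variation $A_{\mathcal M}$ and the form $\omega$ define an algebraic map $f:\mathcal M\to\mathcal E$. Here $\mathcal E$ is a moduli space of polarised abelian surfaces with a nonzero one-form. The map preserves absolute periods and commutes with scaling.

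The isoperiodic leaves of $\mathcal E$ are immersed upper half-planes, which parametrise the Hodge structures on $P_\phi^\perp\subset A_{\mathcal M}$. If $f$ is constant on every leaf, apply Lemma 6.1. Otherwise let $L$ be good. Since $GL$ is dense, we may replace $L$ by a translate on which $f$ is not constant. Let $D$ be the leaf of $\mathcal E$ containing $f(L)$.

The class $\phi$ is not an eigenform, because the eigenforms for a fixed quadratic order form a proper closed invariant saturated set. By (R7), and Baire's theorem to pass to a commensurable lattice, $\overline D$ has interior in $\mathcal E(\Lambda)$. This interior contains $D$.

By [Vr], $f$ is a locally trivial fibration over a dense Zariski open set $\mathcal E^\circ$. By projectivising, we can take $\mathcal E^\circ$ to be invariant under scaling. The complex multiples of an open subset of $\mathcal E(\Lambda)$ are Zariski dense, so $D$ meets $\mathcal E^\circ$. Therefore $D^\circ=D\cap\mathcal E^\circ$ is the complement of a discrete subset of $D$. It is connected and meets $f(L)$.

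Paths in $D^\circ$ lift to paths in leaves, so $f(L)\supset D^\circ$. Near a point of $D^\circ$, choose finitely many continuous sections of $f$, one through each component of the fibre. Each fibre component lies in one leaf. So above every nearby point of $D^\circ$, one of the sections takes its value in $L$.

By Baire's theorem, one section maps an open subset of $\mathcal E(\Lambda)$ into $\overline L$. Since $\overline L$ is saturated, it has interior in $\mathcal M(\Lambda)$. Now apply Lemma 2.2. ∎

A *cover* will mean a translation cover of a surface of smaller genus. The next proof uses Rauch's variational formula. Related residue arguments appear in [Mö, Ya].

**Proposition 6.3.** *Suppose $g\ge3$ and the forms in $\mathcal H$ have a simple zero. Then every proper saturated invariant subvariety $\mathcal M$ consists of covers.*

*Proof.* Since $\mathcal M$ is proper and saturated, its rank is less than $g$. If it is arithmetic of rank one, it consists of torus covers. In all other cases there are two orthogonal sub-variations of Hodge structure, each containing a holomorphic form not proportional to $\omega$:

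* in rank $\ge2$, take $A_{\mathcal M}$ and $A_{\mathcal M}^\perp$;
* in rank one, take a Galois conjugate $A'\ne A_{\mathcal M}$ and $(A_{\mathcal M}\oplus A')^\perp$.

Let $(X,\omega)\in\mathcal M$, and let $z$ be a simple zero. Near $z$, the function $y=\int_z\omega$ is a double cover of a disc, branched at $0$. Moving the branch point to $t$ gives a family $X_t$ in the leaf, and so in $\mathcal M$. Near the zero, a holomorphic family of holomorphic forms can be written
$$\xi_t=\Big(h(y,t)+\frac{k(y,t)}{\sqrt{y-t}}\Big)dy$$
with $h,k$ holomorphic. It vanishes at the zero exactly when $k(t,t)=0$.

The derivative $\partial_t\xi_t$, taken at fixed $y$, is a meromorphic form representing the derivative of $[\xi_t]$. Its only polar part is $\frac12k(t,t)(y-t)^{-3/2}dy$. By the reciprocity law, its pairing with a holomorphic form $\eta$ is a nonzero multiple of $\xi_t(z)\eta(z)$.

Our two sub-variations are flat and orthogonal. So in one of them, call it $V$, all holomorphic forms vanish at the zero. By analyticity, the same $V$ works for all $t$. For families in $V^{1,0}$ the derivative $\partial_t\xi_t$ is then holomorphic, so $V^{1,0}$ is constant.

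Choose $\xi_t\in V^{1,0}$ with constant class, not proportional to $\omega$. Then $\partial_t\xi_t$ is holomorphic and exact, so it is zero. Thus the holomorphic function $k^2/(y-t)$ does not depend on $t$. It vanishes at $y=t$ for every $t$, so $k\equiv0$. Hence the nonconstant function $F=\xi_0/\omega$ is invariant under the local deck involution of $y$.

The meromorphic functions on $X$ with this invariance form a proper subfield containing $F$. It is the function field of a curve $Y$, with a map $\pi:X\to Y$ of degree at least $2$. The subfield also contains $dF/\omega$. So $\omega=dF/(dF/\omega)$ is the pullback of a form on $Y$, which is necessarily holomorphic. ∎

*Proof of Theorem B.* Put $\mathcal M=\mathcal M_L$. If $\mathcal M=\mathcal H$, use Theorem A. If $\mathcal M$ has rank one, use (R5). If it is arithmetic of rank two, use Proposition 6.2.

In genus three these are all the cases. A saturated subvariety of rank three is $\mathcal H$. A nonarithmetic one of rank two would give two orthogonal four-dimensional symplectic subspaces of a six-dimensional space.

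In cases 2 and 3, a proper $\mathcal M$ consists of covers. In case 3 this is Proposition 6.3. In case 2 it follows from (R6), because a saturated subvariety is not a closed orbit.

Choose $(X,\omega)\in L$ with orbit closure $\mathcal M$, such that no period between distinct zeros is a rational multiple of an absolute period. Almost every point of $L$ qualifies. Let $\pi:X\to Y$ be a translation cover, of degree $d\geq2$, with the genus of $Y$ minimal.

Distinct zeros of $X$ have distinct images, since the absolute periods of $Y$ are rational multiples of those of $X$. So a zero of $Y$ of order $k\geq 1$ has a single preimage, of order $d(k+1)-1$.

If $Y$ has genus at most two, then $A_{\mathcal M}\subset\pi^*H^1(Y)$. So $\mathcal M$ has rank one or is arithmetic of rank two, and we are done.

If $Y$ has only one zero, then near $X$ the leaf is obtained by moving the other branch points on the fixed surface $Y$. By Lemma 6.1, $L$ is closed.

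Otherwise $Y$ lies in a component $\mathcal H'$ of genus at least three with at least two zeros.

* In case 2, $\pi$ intertwines the hyperelliptic involution of $X$ with one of $Y$. The latter exchanges the two zeros of $Y$, so $\mathcal H'$ is hyperelliptic.
* In case 3, $Y$ has a simple zero, because two zeros of order $\ge2$ would give two zeros of $X$ of order $\ge5$.

By minimality $Y$ is not a cover. So, by (R6) or Proposition 6.3, its leaf lies in no proper invariant subvariety of $\mathcal H'$.

Deform $\pi$ by varying $Y$ and the distinct branch points. The deformation space is a finite cover of $\mathcal H'$ with marked points. Its closure $\mathcal N\subset\mathcal H$ is a saturated arithmetic invariant subvariety, with $A_{\mathcal N}=\pi^*H^1(Y)$. The marked points move freely along leaves. So the leaves of the deformation space are lifts of full preimages of leaves of $\mathcal H'$.

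Under a finite covering, a closed set whose image has interior itself has interior, by Baire's theorem. Applied to $\overline{GL}$, this gives $\mathcal M=\mathcal N$.

Every good leaf of $\mathcal N$ contains a point with dense orbit. It therefore comes from a good leaf of $\mathcal H'$, with commensurable periods. By Theorem A for $\mathcal H'$ and the same covering argument, its closure has interior in $\mathcal N(\Lambda)$. Lemma 2.2 completes the proof. ∎
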